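\documentclass[11pt]{article}

\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ep}{\varepsilon}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]

\numberwithin{equation}{section}

\title{Classification of Entire Solutions of the Constant
$Q$-Curvature Equation in Dimensions Three and Four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the solutions of
\[
 \Delta^2u=6e^{4u}\quad\text{in}\quad\R^4,\qquad
 V=\int_{\R^4}e^{4u}\,dx<\infty .
\]
Lin proved in 1998 that if a solution does not come from the round
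sphere, then its singularity at infinity is described by a nonnegative
quadratic form $q\not\equiv0$. We prove that $q$ and $V$ determine the
solution up to translation, and that a pair $(q,V)$ occurs precisely
when
\[
 1-\tfrac14\operatorname{rank}q<V/|\Sph^4|<1 .
\]
For the $Q$-curvature equation of order $n$ in $\R^n$, the
corresponding classification holds when $n=3$, and uniqueness fails
when $n\ge5$. We also classify, without any growth assumption, the
positive solutions of $\Delta^2u=-u^{-7}$ in $\R^3$.
\medskip

\noindent{\it Keywords:} $Q$-curvature, biharmonic equation, isolated
singularity, uniqueness, correlation inequality.

\noindent 2020 Mathematics Subject Classification Codes: 35A02, 35B08,
35J30, 35J61, 53C18.
\end{abstract}

\section{Introduction}\label{sec1}

By a theorem of Chen and Li \cite{CL}, the only solutions of
$-\Delta u=e^{2u}$ in $\R^2$ with $e^{2u}\in L^1(\R^2)$ are
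\begin{equation}\label{sph}
 u(x)=\log\frac{2\mu}{1+\mu^2|x-x_0|^2},\qquad\mu>0 .
\end{equation}
In every dimension we call the functions \eqref{sph} \emph{spherical},
because $e^{2u}|dx|^2$ is the round metric. For $n\ge5$, the positive
solutions of $\Delta^2u=u^{\frac{n+4}{n-4}}$ in $\R^n$ also all come
from the round sphere \cite{L}. In dimensions three and four, the
fourth order equation of constant positive $Q$-curvature has many other
entire solutions, which have an isolated singularity at infinity.

Our purpose is to classify them. In dimension four the problem is
\begin{equation}\label{four}
 \Delta^2u=6e^{4u}\quad\text{in}\quad\R^4,\qquad
 V:=\int_{\R^4}e^{4u}\,dx<\infty .
\end{equation}
Lin \cite{L} showed that, after a translation, every nonspherical
solution satisfies
\begin{equation}\label{asy}
 u(x)=-q(x)-\frac{2V}{|\Sph^4|}\log|x|+O(1)
 \quad\text{as}\quad|x|\to\infty
\end{equation}
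for some nonnegative quadratic form $q\not\equiv0$. It remains to
decide which pairs $(q,V)$ occur and how many solutions belong to each
pair. Our main result answers both questions.

\begin{thm}\label{thm1.1}
Let $q$ be a nonnegative quadratic form on $\R^4$ of rank $r\ge1$ and
let $V>0$. Problem \eqref{four} has a solution satisfying \eqref{asy}
if and only if
\[
 \Bigl(1-\frac r4\Bigr)|\Sph^4|<V<|\Sph^4| .
\]
In this case exactly one such solution $u_{q,V}$ is even, and the
others are its translates by vectors in the null space of $q$. Thus the
solutions of \eqref{four} are the spherical functions and the
translates of the functions $u_{q,V}$.
\end{thm}

Here and below, even means $u(-x)=u(x)$. In dimension three the fourth
order equation is
\begin{equation}\label{three}
 -\Delta^2u=u^{-7},\quad u>0\quad\text{in}\quad\R^3,
\end{equation}
and no condition at infinity is needed.

\begin{thm}\label{thm1.2}
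For each nonnegative quadratic form $q$ on $\R^3$, possibly zero, and
each $\alpha>0$, there is exactly one $C^4$ solution of \eqref{three}
for which
\begin{equation}\label{asy3}
 u(x)-q(x)-\alpha|x|\quad\text{has a finite limit as}\quad|x|\to\infty .
\end{equation}
Every $C^4$ solution of \eqref{three} is a translate of one of these.
\end{thm}

Theorem \ref{thm1.1} is a special case of a result for the problem
\begin{equation}\label{gen}
 (-\Delta)^{n/2}u=(n-1)!\,e^{nu}\quad\text{in}\quad\R^n,\qquad
 V:=\int_{\R^n}e^{nu}\,dx<\infty,\qquad n\ge3 .
\end{equation}
Solutions are taken to be smooth. When $n$ is odd, the operator is
$(-\Delta)^{1/2}(-\Delta)^{(n-1)/2}$ and one requires
$(1+|x|)^{-n-1}\Delta^{(n-1)/2}u\in L^1(\R^n)$.

We use the following structure theorem, proved in \cite{L} for $n=4$,
in \cite{M} for even $n$, in \cite{JMMX} for $n=3$, and in \cite{H2}
for odd $n$. Every solution of \eqref{gen} has the form
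\begin{equation}\label{rep}
 u=v-P,\qquad
 v(x)=\frac2{|\Sph^n|}\int_{\R^n}\log\frac{1+|y|}{|x-y|}\,e^{nu(y)}\,dy,
\end{equation}
where $P$ is a polynomial of degree at most $n-1$ which is bounded
below, and
\begin{equation}\label{vasy}
 \frac{v(x)}{\log|x|}\to-\frac{2V}{|\Sph^n|}
 \quad\text{as}\quad|x|\to\infty .
\end{equation}
Moreover, $P$ is constant if and only if $u$ is spherical. We call $P$,
taken modulo constants, the \emph{polynomial of $u$}.

\begin{thm}\label{thm1.3}
Let $n\ge3$, let $q$ be a nonnegative quadratic form on $\R^n$ of rank
$r\ge1$, and let $V>0$. Problem \eqref{gen} has a solution with
polynomial $q$ and volume $V$ if and only if
\begin{equation}\label{range}
 \Bigl(1-\frac rn\Bigr)|\Sph^n|<V<|\Sph^n| .
\end{equation}
In this case exactly one such solution is even, and the others are its
translates by vectors in the null space of $q$. They satisfy
$u=-q-\frac{2V}{|\Sph^n|}\log|x|+O(1)$ as $|x|\to\infty$.
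\end{thm}

A polynomial of degree at most three which is bounded below has the
form $q(x-x_0)+c$. Hence for $n=3$ and $n=4$, Theorem \ref{thm1.3}
accounts for all nonspherical solutions.

\begin{cor}\label{cor1.1}
Let $n=3$ or $4$. Modulo rigid motions and the dilations
$u\mapsto u(\mu\,\cdot)+\log\mu$, the nonspherical solutions of
\eqref{gen} are in one-to-one correspondence with the tuples
$(a_1,\dots,a_n,V)$ such that
\[
 a_1\ge\dots\ge a_n\ge0,\qquad a_1+\dots+a_n=1,
\]
and \eqref{range} holds, where $r$ is the number of nonzero $a_k$. The
even solution with polynomial $q=\sum a_kx_k^2$ and volume $V$ is
invariant under every orthogonal map which preserves $q$.
\end{cor}

In higher dimensions $P$ can have degree four, and a classification of
this kind is no longer possible.

\begin{thm}\label{thm1.4}
Let $n\ge3$. Every nonspherical solution of \eqref{gen} is determined
up to translation by its polynomial and its volume if and only if
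$n\le4$.
\end{thm}

The proof of Theorem \ref{thm1.3} rests on a comparison principle for
Fourier transforms, which is the subject of Section \ref{sec3}. The
density $\rho=e^{nu}/V$ is a fixed point of a map which turns out to be
increasing when densities are ordered by their Fourier transforms. This
allows us to place a third solution above any two given ones. The
moment $\int q\rho$ is strictly decreasing for this order, while a
Pohozaev identity gives it the same value for all solutions. Uniqueness
follows, and no symmetry has to be known in advance.

The comparison principle is adapted from the correlation inequalities
of Ginibre \cite{G} and of Messager, Miracle-Sol\'e, and Pfister
\cite{MMP}. The latter authors used them to prove uniqueness of
equilibrium states for lattice spin systems. Replacing a Fourier
transform by its modulus is also the idea behind the symmetry results
of Lenzmann and Sok \cite{LS} for minimizers. Theorem \ref{thm1.2} has
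a different proof, because the kernel $|x-y|$ is convex. There we use
McCann's displacement convexity \cite{Mc}, which was applied to
minimizers of closely related functionals in \cite{CDDFH}.

Problems \eqref{four} and \eqref{three} belong to the class of
equations to which Ghergu, Moradifam, and Taliaferro \cite{GMT}
proposed to apply their results on the inequality $-\Delta^mw\ge0$,
$w\ge0$. One takes $w=\sup u-u$ and $w=u$ respectively. For $m=2$ and
$n\ge3$ they obtained the optimal bound $w=O(|x|^2)$ at infinity, and a
representation formula in which the polyharmonic part of the
singularity has finitely many coefficients. Theorems \ref{thm1.1} and
\ref{thm1.2} say which singularities the entire solutions of the two
geometric equations have, and that the singularity determines a
solution which does not come from the sphere.

Several parts of our theorems were known. The inequality $V<|\Sph^n|$
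is in \cite{L} for $n=4$ and in \cite{JMMX} for $n=3$. Reflection
symmetry in the directions where $q$ is nondegenerate is in \cite{L}.
Radial nonspherical solutions were found by Chang and Chen \cite{CC}.
Existence for positive definite $q$ is due to Wei and Ye \cite{WY} when
$n=4$; see \cite{H1,HM,JMMX} for other dimensions and \cite{HYZ} for
further existence results. For \eqref{three}, Choi and Xu \cite{CX}
classified the solutions of exactly linear growth, McKenna and Reichel
\cite{MR} studied radial solutions, and Hyder and Wei \cite{HW}
constructed nonradial ones.

The principal new assertion is uniqueness. The closest results we know
concern one-dimensional or radial problems, as in \cite{AL,CaC}. We do
not treat solutions of \eqref{gen} with infinite volume.

\section{Preliminary results}\label{sec2}

This section contains three lemmas. Lemma \ref{lem2.1} expresses
logarithmic potentials through Fourier transforms. Lemmas \ref{lem2.2}
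and \ref{lem2.3} concern the fixed point equation to which \eqref{gen}
will be reduced.

Let $\cA$ be the set of bounded probability densities $\sigma$ on
$\R^n$ such that $\int|x|^\delta\sigma<\infty$ for some $\delta\in(0,1]$.
For $\sigma\in\cA$ put $\wh\sigma(\eta)=\int e^{-i\eta\cdot x}\sigma(x)\,dx$ and
\[
 L\sigma(x)=\int\log|x-y|\,\sigma(y)\,dy,\qquad
 I(\sigma)=\int\sigma L\sigma,\qquad S(\sigma)=\int\sigma\log\sigma .
\]
These quantities are finite. Jensen's inequality gives
\begin{equation}\label{gibbs}
 \int g\sigma\le S(\sigma)+\log\int e^g,
\end{equation}
with equality when $\sigma=e^g/\int e^g$. We also use the logarithmic
Hardy--Littlewood--Sobolev inequality \cite{B,CaL}: for each $k\ge1$
there is a constant $C_k$ such that, with the same definitions in $\R^k$,
\begin{equation}\label{hls}
 S(\sigma)+kI(\sigma)\ge-C_k\quad\text{for all}\quad\sigma\in\cA .
\end{equation}

Let $d\lambda=|\Sph^{n-1}|^{-1}|\eta|^{-n}d\eta$, let $\chi$ be the
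characteristic function of the unit ball, and set
\[
 E(t)=\int_{|\eta|<t}(1-\cos\eta_1)\,d\lambda .
\]
The mean of $\cos\eta_1$ over the sphere $|\eta|=t$ is
$O(t^{-(n-1)/2})$. So for some constant $\gamma$,
\begin{equation}\label{E}
 E(t)-\log t\to\gamma\quad\text{as}\quad t\to\infty,\qquad
 |E(t)-\log(1+t)|\le C\quad\text{for}\quad t\ge0 .
\end{equation}
Let $\cB$ be the real vector space of bounded continuous functions
$b\colon\R^n\to\mathbb C$ such that $b(-\eta)=\overline{b(\eta)}$ and
\[
 \|b\|:=\int|b(0)\chi-b|\,d\lambda<\infty .
\]
For $b\in\cB$ define the real continuous function
\[
 \Lambda b(x)=\int\bigl(b(0)\chi(\eta)-e^{i\eta\cdot x}b(\eta)\bigr)\,d\lambda .
\]

\begin{lem}\label{lem2.1}
If $b\in\cB$ then
\begin{equation}\label{Lam}
 |\Lambda b(x)-b(0)E(|x|)|\le\|b\|\quad\text{for}\quad x\in\R^n .
\end{equation}
If $\sigma,\tau\in\cA$ then $\wh\sigma\in\cB$ and
\begin{gather}
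 \Lambda\wh\sigma=L\sigma+\gamma,\qquad
 \int_{|\eta|<1}(1-\wh\sigma)\,d\lambda=\int E(|x|)\sigma(x)\,dx,\label{LL}\\
 \int\tau L\sigma
 =\int\bigl(\chi-\wh\sigma\,\overline{\wh\tau}\bigr)\,d\lambda-\gamma .\label{II}
\end{gather}
\end{lem}

\begin{proof}
Estimate \eqref{Lam} follows from
\[
 \Lambda b(x)=b(0)\int\chi\,(1-e^{i\eta\cdot x})\,d\lambda
 +\int e^{i\eta\cdot x}(b(0)\chi-b)\,d\lambda .
\]
We have $|1-\wh\sigma(\eta)|\le C|\eta|^\delta$ and $\wh\sigma\in L^2$,
so $\wh\sigma\in\cB$. For $N\ge1$, Fubini's theorem gives
\[
 \int_{|\eta|<N}\bigl(\chi-e^{i\eta\cdot x}\wh\sigma\bigr)\,d\lambda
 =\int\bigl(E(N|x-y|)-\log N\bigr)\sigma(y)\,dy .
\]
Taking $N=1$ and $x=0$ we get the second identity in \eqref{LL}. By
\eqref{E}, we have $|E(Nt)-\log N|\le C+|\log t|$, so the first identity
follows on letting $N\to\infty$. Integrating it against $\tau$ gives
\eqref{II}.
\end{proof}

For a polynomial $P\ge0$ and $b\in\cB$ let
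\[
 G(P,b)=\frac{e^{-P-\Lambda b}}{\int e^{-P-\Lambda b}}
\]
whenever the denominator is finite. By \eqref{E} and \eqref{Lam}, the
numerator lies between two positive multiples of $e^{-P}(1+|x|)^{-b(0)}$.

Until the end of Section \ref{sec4}, $q\not\equiv0$ is a nonnegative
quadratic form and $d<n$ is the dimension of its null space. When
convenient we choose coordinates in which $q=\sum a_kx_k^2$. The
density $G(q,b)$ is defined exactly when $d=0$ or $b(0)>d$. In that
case it belongs to $\cA$ and $\int q\,G(q,b)<\infty$.

Given $P$ and $\kappa>0$, define for $\sigma\in\cA$
\[
 \cT\sigma=G(P,\kappa\wh\sigma)
 =\frac{e^{-P-\kappa L\sigma}}{\int e^{-P-\kappa L\sigma}},\qquad
 F(\sigma)=S(\sigma)+\int P\sigma+\frac\kappa2I(\sigma).
\]
By \eqref{hls},
\begin{equation}\label{low1}
 F(\sigma)\ge\Bigl(1-\frac\kappa{2n}\Bigr)S(\sigma)+\int P\sigma-C(n,\kappa).
\end{equation}

\begin{lem}\label{lem2.2}
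Suppose $\sigma$ and $\tau=\cT\sigma$ belong to $\cA$, and $F(\sigma)$
and $F(\tau)$ are finite. Then
\begin{equation}\label{dec}
 F(\tau)\le F(\sigma)-\frac\kappa2\int|\wh\tau-\wh\sigma|^2\,d\lambda .
\end{equation}
If $P=q$ then also
\begin{equation}\label{low2}
 F(\tau)\ge\Bigl(\frac\kappa2-d\Bigr)I(\tau)-C(q).
\end{equation}
\end{lem}

\begin{proof}
By \eqref{gibbs} with $g=-P-\kappa L\sigma$,
\[
 S(\tau)+\int(P+\kappa L\sigma)\tau\le S(\sigma)+\int(P+\kappa L\sigma)\sigma .
\]
Therefore
$F(\tau)-F(\sigma)\le\frac\kappa2\bigl(I(\tau)-2\int\tau L\sigma+I(\sigma)\bigr)$,
and \eqref{II} gives \eqref{dec}.

If $d=0$ then \eqref{low2} is \eqref{gibbs} with $g=-q$. Suppose
$d\ge1$. Let $x''$ be the projection of $x$ onto the null space of $q$,
and let $\tau''$ be the marginal density of $x''$. It is bounded,
because $\tau$ is at most a multiple of $e^{-q}$. We use \eqref{gibbs}
with $g=\log\tau''(x'')-q$, then \eqref{hls} in $\R^d$, and then
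$|x''-y''|\le|x-y|$, to obtain
\[
 S(\tau)+\int q\tau\ge S(\tau'')-C\ge-dI(\tau'')-C\ge-dI(\tau)-C .
\]
This is \eqref{low2}.
\end{proof}

\begin{lem}\label{lem2.3}
Suppose $\kappa>0$ and
\begin{equation}\label{mf}
 \rho=G(q,\kappa\wh\rho),\qquad\rho\in\cA .
\end{equation}
Then $2d<\kappa<2n$ and
\begin{equation}\label{poh}
 2\int q\rho=n-\frac\kappa2 .
\end{equation}
\end{lem}

\begin{proof}
Since $\rho$ is bounded and integrable, $L\rho$ is $C^1$, and
\[
 -\partial_k\rho(x)=\rho(x)\Bigl(2a_kx_k
 +\kappa\int\frac{x_k-y_k}{|x-y|^2}\rho(y)\,dy\Bigr).
\]
Let $\zeta\in C_0^\infty(\R^n)$ equal $1$ near the origin. Multiply by
$\varphi_R(x)=x_k\zeta(x/R)$, integrate, and symmetrize the double
integral. This gives
\[
 \int\rho\,\partial_k\varphi_R=2a_k\int x_k\varphi_R\,\rho
 +\frac\kappa2\iint\frac{(x_k-y_k)(\varphi_R(x)-\varphi_R(y))}{|x-y|^2}
 \rho(x)\rho(y)\,dx\,dy .
\]
The functions $\varphi_R$ are uniformly Lipschitz, so dominated
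convergence yields
\[
 1=2a_k\int x_k^2\rho
 +\frac\kappa2\iint\frac{(x_k-y_k)^2}{|x-y|^2}\rho(x)\rho(y)\,dx\,dy,
\]
where the first term on the right is absent if $a_k=0$. Summing over
all $k$ we get \eqref{poh}, and hence $\kappa<2n$. Summing over the
$d<n$ indices with $a_k=0$ we get $d<\kappa/2$.
\end{proof}

\section{Comparison principle}\label{sec3}

The next theorem takes the place of the maximum principle. Its proof
uses Ginibre's method of duplicate variables \cite{G,MMP}.

\begin{thm}\label{thm3.1}
Let $q_1\le q_2$ be nonzero nonnegative quadratic forms and let
$b_1,b_2\in\cB$ satisfy $|b_1|\le b_2$. Suppose the densities
$\rho_j=G(q_j,b_j)$ are defined.
\begin{itemize}
\item[(i)] We have $|\wh\rho_1|\le\wh\rho_2$ in $\R^n$.
\item[(ii)] If $|\wh\rho_1|\equiv\wh\rho_2$ then $\rho_1$ is a
translate of $\rho_2$.
\item[(iii)] If $q_1=q_2=q$ and $|b_1|\not\equiv b_2$ then
$\int q\rho_1>\int q\rho_2$.
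\end{itemize}
\end{thm}

\begin{proof}
Note that $b_2$ is real, so $b_2$ and $\rho_2$ are even. Call a kernel
$K(s,t)$ \emph{positive} if every finite matrix $(K(s_i,s_j))$ is
Hermitian and nonnegative definite. Sums, products, and pointwise
limits of positive kernels are positive, the case of products being
Schur's theorem. Hence so are their exponentials.

We first show that $\rho_1(s+t)\rho_2(s-t)$ is a positive kernel. Fix
$\eta$, write $b_1(\eta)=|b_1(\eta)|e^{i\theta}$, and put
$\phi(s)=\eta\cdot s+\theta/2$. Then
\begin{multline*}
 \re\bigl[b_1e^{i\eta\cdot(s+t)}+b_2e^{i\eta\cdot(s-t)}\bigr]\\
 =(b_2+|b_1|)\cos\phi(s)\cos\phi(t)+(b_2-|b_1|)\sin\phi(s)\sin\phi(t),
\end{multline*}
which is a positive kernel. So is its integral $k_\ep(s,t)$ over
$|\eta|>\ep$ with respect to $\lambda$. By the definition of $\Lambda$,
\[
 -\Lambda b_1(s+t)-\Lambda b_2(s-t)
 =\lim_{\ep\to0}\bigl[k_\ep(s,t)+(b_1(0)+b_2(0))\log\ep\bigr],
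\]
and thus the exponential of the left side is a positive kernel. Write
$q_j(x)=x\cdot A_jx$ and $w=e^{-q_1-q_2}$. The kernel
\[
 e^{-q_1(s+t)-q_2(s-t)}=w(s)w(t)\,e^{2s\cdot(A_2-A_1)t}
\]
is positive too. Taking the product proves our assertion.

Now let $x=s+t$ and $y=s-t$. It follows that
\begin{equation}\label{key}
 \iint g\Bigl(\frac{x+y}2\Bigr)\,\overline{g\Bigl(\frac{x-y}2\Bigr)}\,
 \rho_1(x)\rho_2(y)\,dx\,dy\ge0
\end{equation}
for every continuous $g$ for which the integral converges absolutely.
Indeed, for compactly supported $g$ the integral is a limit of
nonnegative Riemann sums, and the general case follows by cutting off
$g$. Choosing $g(s)=\sum c_je^{-2i\xi_j\cdot s}$, we find that
\[
 M(\xi,\eta):=\wh\rho_1(\xi-\eta)\,\wh\rho_2(\xi+\eta)
\]
is a positive kernel. Therefore
$M(\xi,\eta)=\langle e_\xi,e_\eta\rangle$ for some vectors $e_\xi$ in a
Hilbert space.
\medskip

\noindent{\it Proof of (i).} We have
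$\|e_\xi\|^2=\|e_{-\xi}\|^2=\wh\rho_2(2\xi)$ and
$\langle e_\xi,e_{-\xi}\rangle=\wh\rho_1(2\xi)$. So (i) is the
Cauchy--Schwarz inequality.
\medskip

\noindent{\it Proof of (ii).} The Cauchy--Schwarz inequality for
$e_\xi$ and $e_0$ gives $\wh\rho_2(\xi)^4\le\wh\rho_2(2\xi)$. Since
$\wh\rho_2$ is positive near the origin, it is positive everywhere.
Thus $h=\wh\rho_1/\wh\rho_2$ is continuous and $|h|=1$. By the formulas
in the proof of (i), $\|e_\xi-h(2\xi)e_{-\xi}\|^2=0$. Hence
$M(\xi,\eta)=h(2\xi)M(-\xi,\eta)$, that is,
\[
 h(\xi-\eta)=h(2\xi)\,h(-\xi-\eta)\quad\text{for all}\quad\xi,\eta\in\R^n .
\]
So $h$ is a continuous character, $h(\xi)=e^{-i\xi\cdot x_0}$, and
$\rho_1=\rho_2(\cdot-x_0)$.
\medskip

\noindent{\it Proof of (iii).} Choose an even function
$\psi\in C_0^\infty(\R^n\setminus\{0\})$, $\psi\not\equiv0$, with
$0\le\psi\le b_2-|b_1|$. Let $\nu$ be the measure $\psi\,d\lambda$ and
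let $\rho_3=G(q,b_2-\psi)$. Then for some $c>0$,
\[
 \rho_2=c\,e^{\Psi}\rho_3\quad\text{where}\quad
 \Psi(y)=\int e^{-i\eta\cdot y}\,d\nu(\eta).
\]
Put $\bar q=\int q\rho_1$ and $H=(\bar q-q)\rho_3$. Then
\[
 \wh H(\eta)=\sum_{a_k>0}a_k\iint(x_k+y_k)(x_k-y_k)\,e^{-i\eta\cdot y}
 \rho_1(x)\rho_3(y)\,dx\,dy .
\]
Since $|b_1|\le b_2-\psi$, inequality \eqref{key} holds with $\rho_3$
in place of $\rho_2$. Applying it to $g(s)=2s_ke^{-i\eta\cdot s}$ shows
that $\wh H\ge0$. Since $H\not\equiv0$, we have $\wh H>0$ on a nonempty
open set. Expanding the exponential,
\[
 \bar q-\int q\rho_2=c\int He^{\Psi}
 =c\sum_{j=0}^\infty\frac1{j!}\int\wh H\,d\nu^{*j},
\]
where $\nu^{*j}$ is the $j$-fold convolution and $\nu^{*0}$ is the Dirac
mass at $0$. Every term is nonnegative. Because $\nu$ is even,
$\nu*\nu$ has positive density on some ball $B_\delta(0)$, and so
$\nu^{*2j}$ has positive density on $B_{j\delta}(0)$. Hence some term
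is positive.
\end{proof}

\section{Proofs of Theorems \ref{thm1.1} and \ref{thm1.3} and
Corollary \ref{cor1.1}}\label{sec4}

Throughout this section $\cT\sigma=G(q,\kappa\wh\sigma)$. We begin by
constructing solutions of \eqref{mf} from subsolutions and
supersolutions.

\begin{lem}\label{lem4.1}
Let $2d<\kappa<2n$, and let $\sigma_0\in\cA$ satisfy $\wh\sigma_0\ge0$
and $\int q\sigma_0<\infty$.
\begin{itemize}
\item[(i)] If $\wh{\cT\sigma_0}\ge\wh\sigma_0$ then \eqref{mf} has a
solution with $\wh\rho\ge\wh\sigma_0$.
\item[(ii)] If $\wh{\cT\sigma_0}\le\wh\sigma_0$ then \eqref{mf} has a
solution with $0\le\wh\rho\le\wh\sigma_0$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\sigma_{j+1}=\cT\sigma_j$. By Theorem \ref{thm3.1}(i) and
induction, $0\le\wh\sigma_j\le1$, and the sequence $\wh\sigma_j$ is
nondecreasing in case (i) and nonincreasing in case (ii). By
\eqref{dec}, $F(\sigma_j)\le F(\sigma_0)$. We claim that the monotone
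nonnegative sequences
\[
 l_j=\int_{|\eta|<1}(1-\wh\sigma_j)\,d\lambda,\qquad
 m_j=\int_{|\eta|>1}\wh\sigma_j\,d\lambda
\]
are bounded. Below, $C$ does not depend on $j$.
\medskip

\noindent{\bf Case (i).} Here $l_j\le l_0$, so
$\int\log(1+|x|)\sigma_j\le C$ by \eqref{E} and \eqref{LL}. Since
$\kappa<2n$, \eqref{low1} gives $S(\sigma_j)\le C$. Now \eqref{gibbs}
with $g=-\log|x|-n\log(1+|x|)$ shows that $-L\sigma_j(0)\le C$. By
\eqref{LL} at $x=0$,
\[
 m_j=l_j-L\sigma_j(0)-\gamma\le C .
\]

\noindent{\bf Case (ii).} Here $m_j\le m_0$. Since $\kappa>2d$,
\eqref{low2} gives $I(\sigma_j)\le C$. By \eqref{II} and the inequality
$\wh\sigma_j^{\,2}\le\wh\sigma_j$,
\[
 l_j\le I(\sigma_j)+m_j+\gamma\le C .
\]

This proves the claim. By monotonicity,
\[
 \|\wh\sigma_i-\wh\sigma_j\|=|l_i-l_j|+|m_i-m_j|\to0
 \quad\text{as}\quad i,j\to\infty .
\]
So by \eqref{Lam}, $\Lambda\wh\sigma_j$ converges uniformly on $\R^n$
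to a function $W=\log(1+|x|)+O(1)$. Hence $\sigma_{j+1}$ converges in
$L^1$ to a density $\rho=ce^{-q-\kappa W}\in\cA$. Then
$\wh\sigma_j\to\wh\rho$ pointwise, and $\|\wh\sigma_j-\wh\rho\|\to0$ by
Fatou's lemma. Thus $W=\Lambda\wh\rho$ and $\rho$ solves \eqref{mf}.
\end{proof}

\begin{pro}\label{pro4.1}
Let $\kappa>0$. Equation \eqref{mf} has a solution if and only if
$2d<\kappa<2n$. In this case exactly one solution is even, and the
solutions are its translates by vectors in the null space of $q$.
\end{pro}

\begin{proof}
Necessity is contained in Lemma \ref{lem2.3}. Suppose $2d<\kappa<2n$.

To prove existence, let $q'=q+|x|^2$ and let $\tau$ be the Gaussian
$G(q',0)$. By Theorem \ref{thm3.1}(i), the Fourier transform of
$G(q',\kappa\wh\tau)$ is at least $\wh\tau$. So Lemma \ref{lem4.1}(i),
applied to $q'$, gives $\sigma_0=G(q',\kappa\wh\sigma_0)$ with
$\wh\sigma_0\ge0$. Since $q\le q'$, Theorem \ref{thm3.1}(i) implies
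$0\le\wh{\cT\sigma_0}\le\wh\sigma_0$. Lemma \ref{lem4.1}(ii) now gives
a solution of \eqref{mf}. It is even because its Fourier transform is
real.

To prove uniqueness, let $\rho_1$ and $\rho_2$ be any two solutions and
put
\[
 b=\max\{|\wh\rho_1|,|\wh\rho_2|\},\qquad\sigma_0=G(q,\kappa b).
\]
Here $b\in\cB$, because $b(0)=1$ and
$|\chi-b|\le|\chi-\wh\rho_1|+|\chi-\wh\rho_2|$. Theorem
\ref{thm3.1}(i) gives $\wh\sigma_0\ge|\wh\rho_j|$ for $j=1,2$. Thus
$\wh\sigma_0\ge b$, and a second application gives
$\wh{\cT\sigma_0}\ge\wh\sigma_0$. By Lemma \ref{lem4.1}(i) there is a
solution $\rho$ such that
\[
 \wh\rho\ge|\wh\rho_j|\quad\text{for}\quad j=1,2 .
\]
By \eqref{poh}, $\int q\rho_j=\int q\rho$. Therefore
$|\wh\rho_j|\equiv\wh\rho$ by Theorem \ref{thm3.1}(iii), and then
$\rho_j=\rho(\cdot-z_j)$ for some $z_j\in\R^n$ by Theorem
\ref{thm3.1}(ii).

A translate $\rho(\cdot-z)$ solves \eqref{mf} exactly when
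$q(x)-q(x-z)$ is constant, that is, when $z$ lies in the null space of
$q$. Finally, if $\rho$ and $\rho(\cdot-z)$ are both even, then $\rho$
has period $2z$, and integrability forces $z=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1.3}]
Let $\kappa=2nV/|\Sph^n|$ and $d=n-r$, so that \eqref{range} reads
$2d<\kappa<2n$.

Suppose $u$ solves \eqref{gen} with polynomial $q$ and volume $V$, and
let $\rho=e^{nu}/V$. Since $|x-y|\le(1+|x|)(1+|y|)$, it follows from
\eqref{rep} that $\rho\ge ce^{-nq}(1+|x|)^{-\kappa}$. As $\rho$ is
integrable, $\kappa>d$. By \eqref{vasy},
$\rho\le Ce^{-nq}(1+|x|)^{-\kappa'}$ for some $\kappa'>d$. Hence
$\rho\in\cA$, and \eqref{rep} becomes
\begin{equation}\label{red}
 \rho=G(nq,\kappa\wh\rho).
\end{equation}

Conversely, suppose $\rho\in\cA$ solves \eqref{red}, and let
$u=\frac1n\log(V\rho)$. Then
\begin{equation}\label{conv}
 u(x)=-q(x)+\frac2{|\Sph^n|}\int\log\frac1{|x-y|}\,e^{nu(y)}\,dy+c .
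\end{equation}
This function is smooth, because $\rho\in C^k$ implies
$L\rho\in C^{k+1}$. It solves \eqref{gen}, because
$(-\Delta)^{n/2}\log\frac1{|x|}=\frac12(n-1)!\,|\Sph^n|\,\delta_0$ and
$(-\Delta)^{n/2}$ annihilates polynomials of degree less than $n$.

The theorem now follows from Proposition \ref{pro4.1} applied to $nq$.
The asymptotic formula follows from \eqref{conv} and Lemma \ref{lem2.1}.
\end{proof}

\begin{proof}[Proofs of Theorem \ref{thm1.1} and Corollary \ref{cor1.1}]
When $n\le4$, every nonspherical solution has a translate whose
polynomial is a nonzero nonnegative quadratic form. By \eqref{rep} and
\eqref{vasy}, a solution of \eqref{four} which satisfies \eqref{asy}
has polynomial $q$. So Theorem \ref{thm1.1} follows from Theorem
\ref{thm1.3}.

If $O$ is orthogonal and $\mu>0$, then replacing $u$ by
$u(\mu Ox)+\log\mu$ preserves $V$ and replaces $q$ by $\mu^2q(Ox)$.
Translations change neither $V$ nor the quadratic part of the
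polynomial. Both assertions of Corollary \ref{cor1.1} thus follow from
the existence and uniqueness of the even solution.
\end{proof}

\section{Proof of Theorem \ref{thm1.2}}\label{sec5}

We first show that every solution satisfies an integral equation, and
then prove uniqueness and existence for that equation.

\begin{lem}\label{lem5.1}
Let $u$ be a $C^4$ solution of \eqref{three} and let $f=u^{-7}$. Then
$f\le C(1+|x|)^{-7}$ and, after a translation,
\begin{equation}\label{int3}
 u(x)=q(x)+\frac1{8\pi}\int|x-y|f(y)\,dy+c,\qquad\int yf(y)\,dy=0,
\end{equation}
where $q$ is a nonnegative quadratic form and $c$ is a constant.
\end{lem}

\begin{proof}
We use two results from \cite{GMT} on nonnegative $C^4$ solutions of
$-\Delta^2w\ge0$ in dimension three. A solution outside a ball is
$O(|x|^2)$ at infinity \cite[Theorem 1.2]{GMT}. For a solution in a
punctured ball, $|x|^2\Delta^2w$ is integrable near the origin
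\cite[Lemma 2.4]{GMT}. We apply the first to $u$, and the second to
$w(x)=|x|u(x/|x|^2)$, for which $-\Delta^2w=|x|^{-7}f(x/|x|^2)$. This
gives
\begin{equation}\label{gmt}
 u(x)=O(|x|^2)\quad\text{as}\quad|x|\to\infty,\qquad
 \int\frac{f(y)}{1+|y|}\,dy<\infty .
\end{equation}
Let
\[
 N(x)=\frac1{8\pi}\int\Bigl(|x-y|-|y|+\frac{x\cdot y}{|y|}\Bigr)f(y)\,dy .
\]
The kernel is convex in $x$ and lies between $0$ and
$4|x|^2/\max\{|x|,|y|\}$. So $N$ is convex, $N=o(|x|^2)$ at infinity,
and $-\Delta^2N=f$. By Liouville's theorem, $u-N$ is a polynomial of
degree at most two. Its quadratic part $q(x)=x\cdot Ax$ is nonnegative
because $u>0$. Hence $u$ is convex.

Suppose $u$ does not tend to infinity as $|x|\to\infty$. By convexity
it is then nonincreasing in some direction $e$, and so it is bounded on
$\{x+te:|x|<1,\ t>0\}$. This contradicts \eqref{gmt}. Consequently
$u\ge c_0(1+|x|)$ for some $c_0>0$, which gives the bound for $f$.

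We can now write
\[
 u(x)=q(x)+p\cdot x+\frac1{8\pi}\int|x-y|f(y)\,dy+c,\qquad p\in\R^3,
\]
and this form persists when we translate so that $\int yf=0$. We have
$\int f\nabla u=-\frac16\int\nabla u^{-6}=0$. The term $q$ contributes
$2A\int xf=0$ to this integral, and the convolution contributes $0$
because $\nabla|x|$ is odd. Hence $p=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1.2}]
By dominated convergence, \eqref{int3} implies \eqref{asy3} with
$8\pi\alpha=\int f$. A translate by $z\ne0$ of a solution of
\eqref{int3} does not satisfy \eqref{asy3} for any $q$ and $\alpha$,
because its expansion contains the terms
$-2x\cdot Az-\alpha\,z\cdot x/|x|$. So it suffices to show that, given
$q$ and $\alpha$, there is exactly one positive solution of
\eqref{int3}, with $c$ unspecified, such that $\int f=8\pi\alpha$.
\medskip

\noindent{\it Uniqueness.} Let $u_1$ and $u_2$ be two such solutions.
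The densities $f_j=u_j^{-7}$ are smooth and positive, with equal mass
and finite second moments. By Brenier's theorem and Caffarelli's
regularity theory, in the form given for the whole space in \cite{CF},
there is a smooth diffeomorphism $\Phi$ of $\R^3$ which is the gradient
of a convex function and pushes $f_1\,dx$ forward to $f_2\,dx$. Thus
$D\Phi$ is symmetric and positive definite, and
\[
 J:=\det D\Phi=\bigl(u_2(\Phi)/u_1\bigr)^7 .
\]
Since $|\nabla u_j|\le C(1+|x|)$, the integral
\[
 X=\int\bigl(\nabla u_1(x)-\nabla u_2(\Phi(x))\bigr)\cdot(x-\Phi(x))\,f_1(x)\,dx
\]
converges absolutely. Write $z=x-y$ and $z'=\Phi(x)-\Phi(y)$. Inserting
\eqref{int3} and symmetrizing, we obtain
\[
 X=2\int q(x-\Phi)f_1+\frac1{16\pi}\iint
 \Bigl(\frac z{|z|}-\frac{z'}{|z'|}\Bigr)\cdot(z-z')\,f_1(x)f_1(y)\,dx\,dy\ge0 .
\]

On the other hand, $f_1\nabla u_1=-\frac16\nabla u_1^{-6}$, and
integration by parts gives
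\[
 \int\nabla u_1\cdot(x-\Phi)f_1=\frac16\int u_1^{-6}(3-\tr D\Phi).
\]
To justify this, insert a radially nonincreasing cutoff $\zeta(x/R)$
equal to $1$ on $B_R(0)$. Since $u_1=O(|x|^2)$, the term containing
$\nabla\zeta$ is at most $C\int_{|x|>R}|x|\,|x-\Phi|f_1$, which tends to
zero. The term containing $\tr D\Phi>0$ converges monotonically.

We add the same identity for $u_2$ and $\Phi^{-1}$, change variables,
and use the arithmetic-geometric mean inequality:
\begin{align*}
 X&=\frac16\int u_1^{-6}\Bigl[3-\tr D\Phi
   +J^{1/7}\bigl(3-\tr\,(D\Phi)^{-1}\bigr)\Bigr]\\
  &\le\frac12\int u_1^{-6}\,(1-J^{1/3})(1-J^{-4/21})\le0 .
\end{align*}
Hence equality holds throughout, so $J=1$ and $\tr D\Phi=3$. Then
$D\Phi$ is the identity and $\Phi$ is a translation. Since $f_1$ and
$f_2$ both have center of mass $0$, we conclude that $u_1=u_2$.
\medskip

\noindent{\it Existence.} Let $m=8\pi\alpha$. For $R>0$ let $K$ be the
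closed convex set of even nonnegative $g\in L^1(\R^3)$ with $\int g=m$
and $\int|x|g\le mR$. For $g\in K$ the function
\[
 W_g(x)=q(x)+\frac1{8\pi}\int(|x-y|-|y|)g(y)\,dy
\]
is even and convex, and it vanishes at $0$. Also
$|\nabla W_g|\le|\nabla q|+\alpha$ and, by Jensen's inequality,
\[
 \alpha\max\{|x|-R,0\}\le W_g(x)\le q(x)+\alpha|x| .
\]
So there is a unique $c_g>0$ for which $\Theta g:=(W_g+c_g)^{-7}$ has
integral $m$, and $c_g$ stays in a compact subset of $(0,\infty)$. The
functions $\Theta g$ are locally uniformly Lipschitz and are bounded by
a fixed multiple of $(1+|x|)^{-7}$. Hence $\Theta(K)$ is relatively
compact in $L^1$. The map $\Theta$ is continuous, by dominated
convergence and the uniqueness of $c_g$.

Since $\Theta g$ is nonincreasing along rays from the origin,
$\int_{|x|<a}|x|\Theta g\le\frac34am$ for every $a>0$. Taking $a=6R/5$
we get
\[
 \int|x|\Theta g\le\frac9{10}mR+\int_{|x|>6R/5}|x|
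 \Bigl(\frac{\alpha|x|}6\Bigr)^{-7}dx\le mR
\]
if $R$ is large. Then $\Theta(K)\subset K$, and Schauder's theorem
gives a fixed point $f$. The positive function $u=W_f+c_f$ satisfies
\eqref{int3} with $f=u^{-7}$. It is therefore a smooth solution of
\eqref{three}.
\end{proof}

\section{Proof of Theorem \ref{thm1.4}}\label{sec6}

For $n\le4$ the assertion follows from Theorem \ref{thm1.3}. The next
proposition settles the case $n\ge5$. Its two solutions are not
translates of each other, since no nontrivial translation preserves
their polynomial modulo constants.

\begin{pro}\label{pro6.1}
Let $n\ge5$ and $0<V<|\Sph^n|$, and put
\[
 P(x)=R^{-2}(x_1^2-R^2)^2+x_2^2+\dots+x_n^2 .
\]
If $R$ is large then \eqref{gen} has two solutions with polynomial
$P/n$ and volume $V$, one of which is even while the other is not.
\end{pro}

\begin{proof}
Let $\kappa=2nV/|\Sph^n|<2n$ and $R\ge1$, and define $\cT$ and $F$ with
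this $P$. Since $\deg P<n$, the argument following \eqref{red} shows
that fixed points of $\cT$ give solutions of \eqref{gen}. Below, $C$
does not depend on $R$.

Because $P\ge(|x_1|-R)^2+x_2^2+\dots+x_n^2$, we have
$\int e^{-P/2}\le C$. So \eqref{gibbs} gives, for $\sigma\in\cA$ and
$x\in\R^n$,
\begin{gather}
 S(\sigma)\ge-\frac12\int P\sigma-C,\label{b1}\\
 \int\log^+\frac1{|x-y|}\,\sigma(y)\,dy\le S(\sigma)+\int P\sigma+C .\label{b2}
\end{gather}
By \eqref{low1} and \eqref{b1}, $F$ is bounded below and
\begin{equation}\label{b3}
 |S(\sigma)|+\int P\sigma\le C\,(1+|F(\sigma)|).
\end{equation}

Let $\sigma_0\in\cA$ have compact support and let
$\sigma_{j+1}=\cT\sigma_j$. By \eqref{dec}, \eqref{b2}, and \eqref{b3},
there is a constant $C'$, depending on $R$ and $\sigma_0$ but not on
$j$, such that
\[
 -C'\le L\sigma_j\le\log(1+|x|)+C' .
\]
Hence $e^P\sigma_j$ is bounded in $L^\infty$. Along a subsequence it
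converges weak-$*$ to a limit $e^P\rho$. Along this subsequence
$\wh\sigma_j\to\wh\rho$ and $L\sigma_j\to L\rho$ pointwise, and so
$\sigma_{j+1}\to\cT\rho$ pointwise. By \eqref{dec},
$\int|\wh\sigma_{j+1}-\wh\sigma_j|^2d\lambda\to0$. Fatou's lemma and
dominated convergence now give
\[
 \cT\rho=\rho\qquad\text{and}\qquad F(\rho)\le F(\sigma_0).
\]

If $\sigma_0$ is even then so is $\rho$, and this gives the first
solution. For the second, let $\sigma_0$ be the uniform density on the
unit ball centered at $(R,0,\dots,0)$. Then
$F(\rho)\le F(\sigma_0)\le C$, so by \eqref{b3}
\[
 |S(\rho)|+\int P\rho\le C\qquad\text{and}\qquad I(\rho)\le C .
\]
In particular, the mass of $\rho$ in the slab $|x_1|\le R/2$ is at most
$CR^{-2}$. Suppose $\rho$ is even and $R$ is large. Then each of the
half spaces $\pm x_1>R/2$ carries mass at least $1/4$, and \eqref{b2}
gives $I(\rho)\ge\frac18\log R-C$. This is impossible for large $R$.
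\end{proof}

\end{document}
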